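\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage[font=footnotesize,labelfont=bf]{caption}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\CG}{\mathcal{G}}

\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Lower Bounds for the Complexity of Billiards\\ in Arbitrary Polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that every polygon has at least $cT^2/(\log T)^2$ generalised diagonals of length at most $T$ and at least $cn^3/(\log n)^2$ billiard words of length $n$, and that on average both bounds hold without the logarithms. The exponents are optimal. We also determine the rate at which the coding of a typical trajectory locates its initial condition.
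\end{abstract}

\section{Introduction}\label{sec:intro}

Billiards in a polygon have zero entropy, so their complexity has to be measured on a finer scale than the exponential one. When the angles are rational multiples of $\pi$, Teichm\"uller theory gives the order of growth of the natural counting functions. To estimate these functions from above and from below in a general polygon is part of the third of Katok's five most resistant problems in dynamics \cite{Katok04}. This article is about the estimates from below.

By a \textit{polygon} we mean a compact connected region $Q\subset\R^2$ bounded by finitely many disjoint simple closed polygonal curves. It may have holes, and its angles are arbitrary. We write $|Q|$ for its area and $\Theta_Q$ for the sum of its interior angles. A \textit{generalised diagonal} is an oriented billiard trajectory from a vertex to a vertex, the edges being included. Let $N(T)$ be the number of generalised diagonals of length at most $T$.

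The \textit{phase space} $V$ consists of the unit vectors which are based in the interior of an edge and point strictly into $Q$. It carries the invariant measure $d\nu=\sin\theta\,dx\,d\theta$, where $x$ is arc length and $\theta$ is the angle with the edge. The first $n$ edges met by the trajectory of $z\in V$, starting with the edge on which $z$ is based, form a word of length $n$. The \textit{complexity} $p(n)$ is the number of words which arise in this way, and the \textit{$n$-cell} $C_n(z)$ is the set of phase points with the same word as $z$. Our result is the following.

\begin{theorem*}
Let $Q$ be any polygon.
\begin{enumerate}
\item There is $c>0$ such that, for all large $T$ and $n$,
\[N(T)\geq \frac{c\,T^2}{(\log T)^2},\qquad p(n)\geq\frac{c\,n^3}{(\log n)^2}.\]
\item On average the logarithms are not needed:
\[\liminf_{T\to\infty}\frac1T\int_0^T\frac{N(t)}{t^2}\,dt\geq\frac{\Theta_Q^2}{8\pi|Q|},\qquad \liminf_{n\to\infty}\frac1n\sum_{k=1}^n\frac{p(k)}{k^3}>0.\]
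\item For $\nu$-almost every $z$ we have $\nu(C_n(z))=n^{-3+o(1)}$. If $Q$ has no holes, then moreover the projections of $C_n(z)$ to the coordinates $x$ and $\theta$ have diameters $n^{-1+o(1)}$ and $n^{-2+o(1)}$ respectively.
\end{enumerate}
\end{theorem*}

For rational polygons, Masur \cite{Masur88,Masur90} proved that $N(T)$ has order $T^2$, and Cassaigne, Hubert and Troubetzkoy \cite{CHT} deduced in the convex case that $p(n)$ has order $n^3$. Hence the exponents in (1) and (2) cannot be raised. The constant in (2) is not far from the truth either: for the unit square it equals $\pi/2$, while $N(T)/T^2$ tends to $6/\pi$.

A cubic lower bound on $p(n)$ has been conjectured for every polygon; see Gutkin's survey \cite{Gutkin}. The main theorem proves this conjecture at the level of the exponent, and proves it with the exact order in the Ces\`aro mean. We do not know how to remove the logarithms from (1), so the inequality $p(n)\geq cn^3$ for \textit{every} $n$ remains open. We say nothing about upper bounds, for which see \cite{Katok87,KNT}.

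To our knowledge, the best lower bound previously known for all polygons is $p(n)\geq cn^2$, due to Troubetzkoy \cite{Troubetzkoy}. It corresponds to linear growth of $N(T)$. Better bounds were available for special classes. Hooper \cite{Hooper} found, for each $k$, open sets of polygons with $N(T)\geq cT(\log T)^k$. Scheglov \cite{Scheglov} obtained the exponent $2/\sqrt3-\eps$ along a subsequence for almost every right triangle. Kr\"uger, Nogueira and Troubetzkoy \cite{KNT} obtained the exponents $2$ and $3$ along a subsequence for a dense $G_\delta$ set of polygons, by approximation with rational ones.

Part (3) is a quantitative counterpart of the uniqueness of the coding of non-periodic trajectories, proved by Galperin, Kr\"uger and Troubetzkoy \cite{GKT} for simply connected polygons and by Li \cite{Li} for polygons with holes. It was shown in \cite{KNT} that almost every $C_n(z)$ contains a ball of radius $n^{-3-o(1)}$, which gives $\nu(C_n(z))\geq n^{-6-o(1)}$.

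We take our strategy from \cite{GKT,Li}. In those papers, vertices which recur close to a trajectory, on its left and on its right, prevent a slowly diverging trajectory from sharing its coding. Li calls them blocking vertices, and deals with holes by observing that a hole cannot fit between two trajectories which are close enough. The recurrence is obtained there from Birkhoff's theorem, which gives no rate. Our main new ingredient is a rate which is optimal up to a logarithm (Proposition~\ref{prop:recurrence}): most trajectories of length $L$ are blocked on both sides within distance $O(L^{-1}\log L)$. It is proved by averaging over directions, and it needs no arithmetic condition on the angles.

Section~\ref{sec:double} passes from polygons to flat surfaces, on which all our estimates for $N(T)$ hold. In Section~\ref{sec:blocking} we define blocking vertices and compute two measures associated with them. Section~\ref{sec:recurrence} contains the recurrence estimate. In Section~\ref{sec:coding} we relate blocking vertices to the coding, taking the holes into account. The main theorem is proved in Section~\ref{sec:proof}, and two elementary lemmas are left to the appendix.

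\section{Flat Surfaces and the Double of a Polygon}\label{sec:double}

A \textit{flat surface} is a closed connected oriented surface $S$ with a Euclidean metric having conical singularities at a finite non-empty set $\Sigma$. The cone angles are arbitrary. We write $S^*=S\setminus\Sigma$, and we denote the area by $A$ and the sum of the cone angles by $\Theta$. We fix $r\in(0,1/2]$ such that the balls of radius $2r$ about the points of $\Sigma$ are disjoint standard cones. The letters $c$ and $C$ stand for positive constants depending only on the surface or the polygon.

Geodesics stop when they reach $\Sigma$. From any point of $S$ there are only finitely many geodesics of bounded length which end in $\Sigma$. A \textit{saddle connection} is an oriented geodesic $\gamma$ from $\Sigma$ to $\Sigma$. Its length $|\gamma|$ exceeds $r$. Let $N_S(T)$ be the number of saddle connections with $|\gamma|\leq T$.

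Let $M$ be the unit tangent bundle of $S^*$. In local Euclidean coordinates $(x_1,x_2,\theta)$, put
\[dm=dx_1\,dx_2\,d\theta,\qquad X=\cos\theta\,\partial_1+\sin\theta\,\partial_2,\qquad Y=-\sin\theta\,\partial_1+\cos\theta\,\partial_2.\]
These are globally defined, and $m(M)=2\pi A$. The field $X$ generates the geodesic flow $\phi_s$, and $Y$ generates the flow $\psi_y$ which moves a vector parallel to itself towards its left. The two fields commute, and both flows preserve $m$ where they are defined. A vector $z\in M$ is \textit{regular} if $\phi_sz$ is defined for all $s\in\R$. At each base point all but countably many vectors are regular.

The \textit{double} of a polygon $Q$ is the flat surface obtained by gluing a front and a back copy of $Q$ along $\partial Q$, with $\Sigma$ the set of vertices. We orient it like the front copy. Its geodesics fold onto billiard trajectories, and
\begin{equation}\label{eq:double}
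A=2|Q|,\qquad \Theta=2\Theta_Q,\qquad N_S(T)\leq 2N(T).
\end{equation}
We regard $V$ as the set of vectors in $M$ which are based on $\partial Q$ and point into the front copy. The geodesic of $z\in V$ crosses $\partial Q$ at times $0=t_1(z)<t_2(z)<\cdots$, entering the two copies in turn. The map $(z,s)\mapsto\phi_sz$ locally carries $\nu\times ds$ to $m$.

A geodesic crosses $\partial Q$ a bounded number of times per unit length. Indeed, during one passage near a vertex of angle $\alpha$ it crosses at most $\pi/\alpha+1$ times, and away from the vertices distinct edges are a definite distance apart. Let $d$ be the diameter of $Q$. It follows that there is $c_0\in(0,d]$ such that, for all large $k$,
\begin{equation}\label{eq:time}
\text{any $k$ consecutive crossings span a time between $c_0k$ and $dk$.}
\end{equation}

\section{Blocking Vertices}\label{sec:blocking}

In this section and the next, $S$ is any flat surface. Let $z\in M$ be regular. For $s\in\R$, let $(-h^-(s),h^+(s))$ be the maximal interval on which $y\mapsto\psi_y\phi_sz$ is defined. On the open set
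\[\Omega_z=\{(s,y)\in\R^2\mid -h^-(s)<y<h^+(s)\}\]
let $F_z(s,y)$ be the base point of $\psi_y\phi_sz$. As $X$ and $Y$ commute, $F_z:\Omega_z\to S^*$ is a local isometry. It unfolds the surface along the trajectory of $z$, which becomes the $s$-axis (see Figure~\ref{fig:blocking}).

\begin{definition}\label{def:blocking}
If $h^+(s)<\infty$, we call $(s,h^+(s))$ a \textit{left blocking vertex} of $z$, with \textit{time} $s$ and \textit{distance} $h^+(s)$. \textit{Right blocking vertices} $(s,-h^-(s))$ are defined in the same way.
\end{definition}

The blocking vertices of \cite{Li} lie on a limiting trajectory. Ours lie at a positive distance, and it is this distance that we shall estimate. The next lemma is proved in the appendix.

\begin{lemma}\label{lem:finite}
Let $\sigma$ be a geodesic segment of finite length in $S^*$ and let $R>0$. Only finitely many geodesics of length at most $R$ start perpendicularly from $\sigma$ and end in $\Sigma$.
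\end{lemma}

Thus a bounded subset of $\R^2$ contains finitely many blocking vertices, and $\Omega_z$ is the plane with a vertical ray removed at each of them. Near a blocking vertex $\Omega_z$ is a slit disc, so $F_z$ extends continuously to the vertex and sends it into $\Sigma$. Consequently, if a segment joins two blocking vertices and its interior lies in $\Omega_z$, then $F_z$ maps it onto a saddle connection $\gamma$ of the same length. We orient such a segment by increasing time. If it has midpoint $(s,y)$ and makes the angle $\vartheta\in(-\pi/2,\pi/2)$ with the $s$-axis, we say that $\gamma$ \textit{appears for $z$ at the position $(s,y,\vartheta)$}.

\begin{figure}[htbp]
\centering
\begin{tikzpicture}[line cap=round]
\draw[->] (-5.6,0)--(5.8,0) node[right] {\scriptsize $s$};
\draw[dotted] (-5.6,1.5)--(5.6,1.5) node[right] {\scriptsize $y=w$};
\foreach \a/\b in {-4.6/0.9,-3.1/1.3,-1.8/0.45,-0.4/1.1,0.8/0.95,2.0/0.6,3.3/1.35,4.5/1.0}
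 {\draw (\a,\b)--(\a,2.1); \fill (\a,\b) circle (1.6pt);}
\foreach \a/\b in {-2.6/-0.7,1.3/-0.5,3.9/-0.9}
 {\draw (\a,\b)--(\a,-1.4); \fill (\a,\b) circle (1.6pt);}
\draw[dashed] (-4.6,0.9)--(-1.8,0.45);
\draw[dashed] (2.0,0.6)--(4.5,1.0);
\draw[line width=1.3pt] (-1.8,0.45)--(2.0,0.6);
\draw[->,line width=1.1pt] (0,0)--(0.6,0);
\node[below] at (0,0) {\scriptsize $z$};
\end{tikzpicture}
\caption{The domain $\Omega_z$ and the blocking vertices of $z$. The thick segment lies on the convex hull of the left blocking vertices and is mapped onto a saddle connection.}
\label{fig:blocking}
\end{figure}

\begin{lemma}\label{lem:measure}
The following statements hold.
\begin{enumerate}
\item Let $k(z)$ be the number of left blocking vertices of $z$ with time in a given interval of length $L$ and distance at most $w$. Then $\int_Mk\,dm=\Theta Lw$. The same holds on the right.
\item Let $\gamma$ be a saddle connection and $B$ a Borel set of positions. The set of $z$ for which $\gamma$ appears at a position in $B$ has measure at most the Lebesgue measure of $B$.
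\end{enumerate}
\end{lemma}

\begin{proof}
In the plane, consider the unit vector of direction $\theta$ in whose frame the origin has coordinates $(s,y)$. It is based at $-(s+iy)e^{i\theta}$. Hence the map from $(s,y,\theta)$ to this vector has Jacobian of absolute value one.

For (1), let $\xi$ be a direction at a cone point; these directions form a union of circles of total length $\Theta$. Follow the ray $\xi$ for a distance $y$, and let $q(\xi,y)$ be the unit vector perpendicular to the ray which has the cone point on its left. A regular vector $z$ has a left blocking vertex at $(s,y)$ exactly when $z=\phi_{-s}q(\xi,y)$ for some $\xi$, which is then unique. All but countably many rays are infinite. On such a ray $q(\xi,y)$ is regular for all but countably many $y$, by Lemma~\ref{lem:finite}. So the map $(s,y,\xi)\mapsto\phi_{-s}q(\xi,y)$ is defined, with regular values, almost everywhere. After unfolding it is locally the planar map above, and (1) follows by a change of variables.

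For (2), let $q(\vartheta)$ be the tangent vector of $\gamma$ at its midpoint, turned by $-\vartheta$. If $\gamma$ appears for $z$ at $(s,y,\vartheta)$, then $z=\phi_{-s}\psi_{-y}q(\vartheta)$. On the open set where it is defined, this function of $(s,y,\vartheta)$ again has Jacobian of absolute value one.
\end{proof}

\section{Recurrence of Blocking Vertices}\label{sec:recurrence}

By Lemma~\ref{lem:measure}, a trajectory of length $L$ has on average about $Lw$ blocking vertices within distance $w$. This leaves open the possibility that they all belong to a small set of trajectories. The next proposition excludes it.

\begin{proposition}\label{prop:recurrence}
Let $0<w\leq\min(r,L)$ and let $I$ be an interval of length $L$. The set of regular vectors having no left blocking vertex with time in $I$ and distance at most $w$ has measure at most
\[C\,\frac{\log(1/w)}{Lw}.\]
The same holds on the right.
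\end{proposition}

For a torus with one marked point this is essentially the free path estimate of Bourgain, Golse and Wennberg \cite{BGW}, which holds without the logarithm. In general we have no Fourier series in the position, and we use Fourier series in the direction instead.

\paragraph{Averaging over directions.}

For a function $u$ on $M$, let $\bar u$ be the function on $S^*$ obtained by taking the mean of $u$ over each fibre. Norms and inner products are those of $L^2(m)$.

\begin{lemma}\label{lem:averaging}
If $u:M\to\R$ is Lipschitz and compactly supported, then
\[\int_S|\nabla\bar u|^2\leq\frac1\pi\,\|Xu\|\,\|Yu\|.\]
\end{lemma}

This is a velocity averaging inequality in the spirit of \cite{GLPS}. The operators $\eta_\pm$ in its proof are those of Guillemin and Kazhdan \cite{GK}, and the comparison of successive Fourier modes is familiar from tensor tomography \cite{PSU}. On surfaces with cone points such operators were used by Forni \cite{Forni} and by Forni and Moll \cite{FM}. What matters for us is that the right hand side is a product, so that slow variation along the flow makes up for fast variation across it.

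\begin{proof}
By approximation in $H^1$ we may assume that $u$ is smooth. Put $\eta_\pm=\frac12(X\mp iY)$. In local coordinates,
\[\eta_\pm=\tfrac12e^{\pm i\theta}(\partial_1\mp i\partial_2).\]
The fields $X$ and $Y$ commute and are skew-symmetric. Hence $\langle Xg,Yg\rangle=\langle Yg,Xg\rangle$ is real for every complex valued $g\in C_c^\infty(M)$, and so $\|\eta_+g\|=\|\eta_-g\|$.

Let $g_k$ denote the $k$-th Fourier component of $g$ with respect to the rotation of the fibres, and put $b_k=\|\eta_+u_k\|^2=\|\eta_-u_k\|^2$. The operators $\eta_\pm$ shift the index by $\pm1$. In particular $\sum b_k=\|\eta_+u\|^2$, so $b_k\to0$. Moreover
\[(Xu)_k=\eta_+u_{k-1}+\eta_-u_{k+1},\qquad -i(Yu)_k=\eta_+u_{k-1}-\eta_-u_{k+1}.\]
The real part of the inner product of these two functions is $b_{k-1}-b_{k+1}$. Summing over $k=1,3,5,\ldots$ we obtain
\[b_0\leq\sum_{k\geq1}\|(Xu)_k\|\,\|(Yu)_k\|\leq\tfrac12\|Xu\|\,\|Yu\|.\]
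In the last step we used that the components of index $k$ and $-k$ of a real function have the same norm. Finally $u_0=\bar u$, so $b_0=\frac\pi2\int_S|\nabla\bar u|^2$.
\end{proof}

We also need the fact that a small disc has logarithmic capacity. The proof is recalled in the appendix. This is the only source of the logarithms in the main theorem.

\begin{lemma}\label{lem:capacity}
Let $0<w\leq r$. If a Lipschitz function $g:S\to\R$ vanishes on the $w$-neighbourhood of $\Sigma$, then
\[\Big(\int_Sg\Big)^2\leq C\log(1/w)\int_S|\nabla g|^2.\]
\end{lemma}

\paragraph{Rectangles without vertices.}

We say that $z\in M$ is \textit{$(L,w)$-free} if there is an orientation preserving local isometry from $(-L,L)\times(-w,w)$ to $S^*$ which takes the vector $(1,0)$ at the origin to $z$. Let $U(L,w)$ be the measure of the set of $(L,w)$-free vectors.

\begin{proof}[Proof of Proposition~\ref{prop:recurrence}]
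Let $0<w\leq\min(r,L)$ and define
\[\rho(z)=\sup\{\lambda>0\mid z\text{ is $(\lambda L,\lambda w)$-free}\}.\]
The base point of $z$ is at distance at least $w\rho(z)$ from $\Sigma$, so $\rho$ is bounded. By placing a smaller rectangle inside a larger one, we see that
\[\rho(\phi_sz)\geq\rho(z)-|s|/L,\qquad \rho(\psi_yz)\geq\rho(z)-|y|/w,\]
and that turning $z$ by an angle $\vartheta$ divides $\rho$ by at most $1+|\vartheta|L/w$. Therefore $\rho$ is locally Lipschitz, with $|X\rho|\leq1/L$ and $|Y\rho|\leq1/w$ almost everywhere.

Put $u=\min(1,\max(0,\rho-1))$. This function vanishes over the $w$-neighbourhood of $\Sigma$, so it is compactly supported and Lipschitz. It equals $1$ on the $(2L,2w)$-free vectors, and its derivatives vanish almost everywhere outside the set of $(L,w)$-free vectors. Lemmas~\ref{lem:capacity} and~\ref{lem:averaging} give
\begin{equation}\label{eq:step}
\begin{split}
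U(2L,2w)^2\leq\Big(2\pi\int_S\bar u\Big)^2&\leq C_1\log(1/w)\,\|Xu\|\,\|Yu\|\\
&\leq C_1\frac{\log(1/w)}{Lw}\,U(L,w),
\end{split}
\end{equation}
where $C_1$ depends only on $S$.

We now remove the factor $2$ from the left hand side. Put
\[\Lambda=\frac{\log(1/w)}{Lw},\qquad a_j=8^{-j}\,U(2^{-j}L,2^{-j}w)\quad(j\geq0).\]
As $w\leq1/2$, we have $\log(2^{j+1}/w)\leq2^{j+1}\log(1/w)$. So \eqref{eq:step}, applied to the pair $(2^{-j-1}L,2^{-j-1}w)$, yields $a_j^2\leq64\,C_1\Lambda\,a_{j+1}$. The sequence $(a_j)$ is bounded, and its supremum $a$ satisfies $a^2\leq64\,C_1\Lambda a$. Hence
\begin{equation}\label{eq:free}
U(L,w)\leq64\,C_1\frac{\log(1/w)}{Lw}.
\end{equation}

By the invariance of $m$ we may take $I=[0,L]$. If $z$ belongs to the set in the proposition, then $\Omega_z$ contains $(0,L)\times(0,w)$, so $\psi_{w/2}\phi_{L/2}z$ is $(L/2,w/2)$-free. The map $\psi_{w/2}\phi_{L/2}$ is injective and preserves $m$, and the result follows from \eqref{eq:free}. On the right we use $\psi_{-w/2}$.
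\end{proof}

\begin{corollary}\label{cor:typical}
Let $S$ be the double of a polygon and let $\eps>0$. For $\nu$-almost every $z\in V$, the following statements hold for all large $L$.
\begin{enumerate}
\item There are a left and a right blocking vertex with times in $[L,5L]$ and distances at most $L^{-1+\eps}$.
\item There is no blocking vertex with time in $[-L,L]$ and distance at most $L^{-1-\eps}$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Proposition~\ref{prop:recurrence}, outside a subset of $M$ of measure $O(j^{-2})$ there are a left and a right blocking vertex with times in $[2^j,2^{j+1}]$ and distances at most $j^32^{-j}$. By Lemma~\ref{lem:measure}, outside a set of measure $O(j^{-2})$ there is no blocking vertex with time in $[-2^j,2^j]$ and distance at most $j^{-2}2^{-j}$. By the Borel--Cantelli lemma, $m$-almost every vector has both properties for all large $j$. By Fubini's theorem, for $\nu$-almost every $z$ there is $s$ such that $\phi_sz$ is such a vector. For large $L$ the interval $[L-s,5L-s]$ contains some $[2^j,2^{j+1}]$, and $[-L-s,L-s]$ is contained in some $[-2^j,2^j]$ with $2^j\leq3L$. Both statements follow.
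\end{proof}

\section{Coding Nearby Trajectories}\label{sec:coding}

In this section $S$ is the double of a polygon $Q$, and $n$ is large.

\paragraph{Fine cells.}

Two trajectories with the same word may pass on different sides of a hole, and then a blocking vertex of one is no obstacle to the other. Following \cite{Li}, we use the width of the holes to exclude this. Choose $\delta>0$ such that no hole fits in a strip of width $2\delta$. If there are no holes, take $\delta=d$. Partition each edge into as few intervals of length at most $\delta$ as possible.

\begin{definition}\label{def:fine}
Two phase points belong to the same \textit{fine $n$-cell} if they belong to the same $n$-cell, their base points lie in the same interval, and their $n$-th points on $\partial Q$ lie in the same interval.
\end{definition}

Each $n$-cell is the union of at most $K$ fine $n$-cells, where $K$ does not depend on $n$. If there are no holes, then $K=1$.

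\begin{lemma}\label{lem:between}
Let $z\in V$ be regular, let $L=t_n(z)$, and let $z'$ lie in the fine $n$-cell of $z$. Unfold both trajectories along their common word, in the coordinates $(s,y)$ of $z$. Then the trajectory of $z'$ lies on the graph of an affine function $g$, and
\[-h^-(s)<g(s)<h^+(s)\qquad\text{for all }s\in[\delta,L-\delta].\]
Moreover $F_z$ maps this part of the graph to the corresponding part of the geodesic of $z'$.
\end{lemma}

\begin{proof}
The unfolded trajectory of $z$ is $[0,L]\times\{0\}$. That of $z'$ is a segment whose ends are within $\delta$ of $(0,0)$ and $(L,0)$. Since $L>2\delta$, it is a graph over an interval containing $[\delta,L-\delta]$, and it lies in the strip $|y|\leq\delta$.

Let $e_1,\ldots,e_n$ be the unfolded edges, and let $Q_k$ be the copy of $Q$ traversed between $e_k$ and $e_{k+1}$. Let $x_k$ and $x_k'$ be the points where the two trajectories meet $e_k$. They cross $e_k$ in the same direction. Hence, if the two lines intersect, the intersection comes before $x_k$ on the first line exactly when it comes before $x_k'$ on the second. It follows that the segments $[x_k,x_k']$ lie between the two lines, in order. Let $W$ be the closed region between the lines from $[x_1,x_1']$ to $[x_n,x_n']$. The segments cut it into pieces $W_1,\ldots,W_{n-1}$, each of which is a quadrilateral or a pair of triangles, possibly degenerate.

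The boundary of $W_k$ consists of one link of each trajectory and of two segments inside edges. So it lies in $Q_k$ and contains no vertex of $Q_k$. Each component of $\R^2\setminus Q_k$ is therefore either contained in $W_k$ or disjoint from it. The first case is impossible, because $W_k$ is bounded and lies in a strip of width $2\delta$. Thus $W_k\subset Q_k$, and $W_k$ contains no vertex of $Q_k$.

Send $W_k$ to the front copy of $Q$ for odd $k$ and to the back copy for even $k$. This defines a map $W\to S^*$ which takes segments to geodesics and preserves lengths and angles. For $s\in[\delta,L-\delta]$, the vertical segment from $(s,0)$ to $(s,g(s))$ lies in $W$. Its image is a geodesic in $S^*$ which starts perpendicularly to $\phi_sz$. This proves both assertions.
\end{proof}

\paragraph{From saddle connections to words.}

For convex polygons the next proposition follows from the exact formula of \cite{CHT}; see \cite{Bedaride,KNT} for extensions of that formula. We give a direct argument which allows holes.

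\begin{proposition}\label{prop:words}
For all large $n$ we have $p(n)\geq\dfrac{n}{7K}\,N_S(c_0n/4)$.
\end{proposition}

\begin{proof}
Let $\CG$ be the set of saddle connections of length at most $c_0n/4$, and put $D=dn$. For $\gamma\in\CG$, let $\sigma_\gamma^\vartheta$ be the geodesic which passes at time $0$ through the midpoint of $\gamma$, in the direction of $\gamma$ turned clockwise by $\vartheta$. As $\CG$ is finite, we can choose $\eps\in(0,\pi/4)$ such that for every $\gamma\in\CG$ the geodesics $\sigma_\gamma^\vartheta$ with $0<\vartheta\leq\eps$ avoid $\Sigma$ during $[-2D,2D]$, and $\sigma_\gamma=\sigma_\gamma^\eps$ avoids $\Sigma$ at all times. We first prove the following claim.

\begin{quote}
$(*)$ Suppose that $\sigma_\gamma$ meets $\gamma'\in\CG$ at a time $t\in[-D,D]$, and that the anticlockwise angle $\beta$ from $\sigma_\gamma$ to $\gamma'$ lies in $(0,\eps]$. Then $t=0$, $\beta=\eps$ and $\gamma'=\gamma$.
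\end{quote}

Unfold the geodesics $\sigma_\gamma^\vartheta$ into the complex plane so that $\sigma_\gamma(t)$ becomes $t$. They sweep out the sector $\{|\zeta|\leq2D,\ 0\leq\arg\zeta<\eps\}$ and its negative, and these contain no cone point. If $t>0$, or if $t=0$ and $\beta<\eps$, then the points $t+\tau e^{i\beta}$ with $0\leq\tau\leq D$ lie in the sector. So $\gamma'$ continues for a distance $D$ without reaching $\Sigma$, which is absurd. If $t<0$ we follow $\gamma'$ backwards instead. Thus $t=0$ and $\beta=\eps$. Then $\gamma'$ and $\gamma$ share a tangent vector, and $(*)$ is proved.

For an integer $j\in[n/3,2n/3]$, let $z(\gamma,j)$ be the tangent vector of $\sigma_\gamma$ at its $j$-th crossing of $\partial Q$ before time $0$. We keep those $j$ for which this vector points into the front copy. There are at least $n/7$ of them for each $\gamma$. It suffices to show that distinct pairs $(\gamma,j)$ give distinct fine $n$-cells.

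Suppose that $z=z(\gamma,j)$ and $z'=z(\gamma',j')$ lie in the same fine $n$-cell, and let $L$ and $g$ be as in Lemma~\ref{lem:between}. Exchanging $z$ and $z'$ changes the sign of the slope $b$ of $g$, so we may assume $b\geq0$. Let $s_0$ be the time from $z$ to $\sigma_\gamma(0)$. By \eqref{eq:time}, both $s_0$ and $L-s_0$ are at least $c_0n/3$. As the two sectors contain no cone point, $\gamma$ appears for $z$ at the position $(s_0,0,\eps)$, as a segment $\Gamma$ from a right blocking vertex to a left blocking vertex. The times of these vertices are within $c_0n/8$ of $s_0$, so they lie in $[\delta,L-\delta]$.

By Lemma~\ref{lem:between}, the graph of $g$ passes strictly above the initial point of $\Gamma$ and strictly below its final point. It therefore crosses $\Gamma$, at the angle $\eps-\arctan b\in(0,\eps]$. Applying $F_z$, we see that $\sigma_{\gamma'}$ meets $\gamma$ at this angle at some time in $[-D,D]$. By $(*)$ this time is $0$, and $b=0$ and $\gamma=\gamma'$. A saddle connection does not repeat a tangent vector, so the crossing is at the midpoint of $\Gamma$. Hence $g=0$, and the time from $z'$ to $\sigma_\gamma(0)$ is also $s_0$. This gives $j=j'$.
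\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

We first count saddle connections on an arbitrary flat surface.

\begin{theorem}\label{thm:surface}
Let $S$ be a flat surface of area $A$ whose cone angles add up to $\Theta$. Then $N_S(T)\geq cT^2/(\log T)^2$ for all large $T$, and
\[\liminf_{T\to\infty}\frac1T\int_0^T\frac{N_S(t)}{t^2}\,dt\geq\frac{\Theta^2}{8\pi A}.\]
\end{theorem}

The two assertions are proved in the next two paragraphs.

\paragraph{Counting at every length.}

Let $L$ be large and put $w=C_2L^{-1}\log L$. If the constant $C_2$ is large enough, the bound in Proposition~\ref{prop:recurrence} is at most $\pi A/2$. Let $G$ be the set of regular vectors which have left blocking vertices at distance at most $w$ in both time intervals $[-2L,-L]$ and $[L,2L]$. Then $m(G)\geq\pi A$.

For $z\in G$, let $P$ be the finite set of left blocking vertices in $[-2L,2L]\times(0,w]$. The lower boundary of the convex hull of $P$ is the graph of a convex function $g$ with values in $(0,w]$, defined on an interval containing $[-L,L]$. The points of $P$ on this graph divide it into segments. Choose one, $\Gamma$, whose time interval contains $0$, as in Figure~\ref{fig:blocking}.

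The interior of $\Gamma$ lies in $\Omega_z$, since otherwise a point of $P$ would lie on or below it. The slope $b$ of $\Gamma$ satisfies $g(\pm L)\geq g(0)\pm bL$ by convexity, so $|b|\leq w/L$. The length of $\Gamma$ is at most $5L$. We have shown that for each $z\in G$ some saddle connection of length at most $5L$ appears at a position in
\[[-2L,2L]\times[0,w]\times[-w/L,w/L].\]
This box has volume $8w^2$. By Lemma~\ref{lem:measure},
\[N_S(5L)\geq\frac{m(G)}{8w^2}\geq\frac{\pi A}{8C_2^2}\,\frac{L^2}{(\log L)^2}.\]
This proves the first assertion of Theorem~\ref{thm:surface}.

\paragraph{Counting on average.}

Here we use only Lemma~\ref{lem:measure}. The argument is a pigeonhole principle of Dirichlet type; for translation surfaces, compare Vorobets \cite{Vorobets}.

Let $0<w<r$, and put $\kappa=\sqrt{1-w^2/r^2}$ and $L=\kappa T$. Let $k(z)$ be the number of left blocking vertices in $[0,L]\times(0,w]$, and order them by time. Between two consecutive ones we have $h^+>w$, so the segment joining them has its interior in $\Omega_z$. Thus at least $k(z)-1$ saddle connections appear for $z$ inside this rectangle, counted with their positions.

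For a given $\gamma$ and a given angle $\vartheta$, the midpoint of such a segment ranges over a rectangle with sides $(L-|\gamma|\cos\vartheta)_+$ and $(w-|\gamma||\sin\vartheta|)_+$. As in the proof of Lemma~\ref{lem:measure}, the position determines $z$ through a map with Jacobian of absolute value one. Integrating the number of appearances over $z$, we obtain
\[\Theta Lw-2\pi A\leq\sum_\gamma\int_{-\pi/2}^{\pi/2}(L-|\gamma|\cos\vartheta)_+\,(w-|\gamma||\sin\vartheta|)_+\,d\vartheta.\]
Where the integrand is positive we have $|\sin\vartheta|<w/r$, so $\cos\vartheta\geq\kappa$ and the first factor is at most $(T-|\gamma|)_+\cos\vartheta$. Also
\[\int_{-\pi/2}^{\pi/2}(w-|\gamma||\sin\vartheta|)_+\cos\vartheta\,d\vartheta=\frac{w^2}{|\gamma|}.\]
Therefore
\[\kappa\,\Theta Tw-2\pi A\leq w^2\sum_\gamma\Big(\frac T{|\gamma|}-1\Big)_+=w^2\,T\int_0^T\frac{N_S(t)}{t^2}\,dt.\]
For large $T$ we may take $w=4\pi A/(\Theta T)$, which gives
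\[\frac1T\int_0^T\frac{N_S(t)}{t^2}\,dt\geq(2\kappa-1)\frac{\Theta^2}{8\pi A}.\]
Since $\kappa\to1$ as $T\to\infty$, the proof of Theorem~\ref{thm:surface} is complete.

\paragraph{Generalised diagonals and words.}

Let $S$ be the double of $Q$. The statements about $N(T)$ in parts (1) and (2) of the main theorem follow from Theorem~\ref{thm:surface} and \eqref{eq:double}. The bound on $p(n)$ in (1) follows from Theorem~\ref{thm:surface} and Proposition~\ref{prop:words}. As $N_S$ is non-decreasing, the same proposition gives
\[\frac{p(k)}{k^3}\geq c\int_{c_0(k-1)/4}^{c_0k/4}\frac{N_S(t)}{t^2}\,dt\]
for all large $k$. Summing over $k$ and using Theorem~\ref{thm:surface} completes the proof of (2).

\paragraph{The size of a typical cell.}

It remains to prove (3). Fix $\eps\in(0,1)$ and a regular $z\in V$ satisfying Corollary~\ref{cor:typical}. Put $L=t_n(z)$, which is comparable to $n$ by \eqref{eq:time}. We describe a phase point $z'$ on the same edge as $z$ by its line $y=a+bs$ in the coordinates of $z$. Then
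\[d\nu=(1+b^2)^{-3/2}\,da\,db.\]
For $z'$ near $z$, the differences of the coordinates $x$ and $\theta$ are comparable to $|a|$ and $|b|$ respectively, with constants depending on $z$.

We begin with the lower bound. Put $w=(2L)^{-1-\eps}$. For large $n$, the rectangle $R=(-2L,2L)\times(-w,w)$ lies in $\Omega_z$. The preimage of $\partial Q$ in $R$ under $F_z$ consists of disjoint chords of $R$, each of length at most $d$. Those which are not within distance $d$ of the short sides must therefore join the two long sides. Hence every line which runs through the whole length of $R$ meets the chords through $(t_1(z),0),\ldots,(t_n(z),0)$ in order, and meets no other chord in between. This shows that
\begin{equation}\label{eq:inner}
C_n(z)\supset\{|a|<w/2,\ |b|<w/(4L)\}.
\end{equation}
In particular $\nu(C_n(z))\geq cn^{-3-2\eps}$ for large $n$.

For the upper bound, let $C_n'(z)$ be the fine $n$-cell of $z$ and put $\eta=(L/100)^{-1+\eps}$. For large $n$, each of the intervals $[L/100,L/20]$ and $[L/10,L/2]$ lies in $[\delta,L-\delta]$ and contains the times of a left and a right blocking vertex at distance at most $\eta$. Let $z'\in C_n'(z)$. By Lemma~\ref{lem:between}, the function $a+bs$ takes a value below $\eta$ and a value above $-\eta$ on each of these intervals. So $|a+bs|\leq\eta$ at some point of each. The intervals are $L/20$ apart, and we conclude that
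\begin{equation}\label{eq:outer}
C_n'(z)\subset\{|a|\leq3\eta,\ |b|\leq40\eta/L\}.
\end{equation}
In particular $\nu(C_n'(z))\leq Cn^{-3+2\eps}$ for large $n$. If $Q$ has no holes, then $C_n'(z)=C_n(z)$, and \eqref{eq:inner} and \eqref{eq:outer} give all of (3) when $\eps$ tends to zero along a sequence.

In general, each $n$-cell contains at most $K$ fine cells. Hence
\[\nu\{z\mid \nu(C_n'(z))<n^{-\eps}\nu(C_n(z))\}\leq Kn^{-\eps}\nu(V).\]
This is summable over $n=2^j$. For almost every $z$ we therefore have $\nu(C_n(z))\leq Cn^{-3+3\eps}$ whenever $n$ is a large power of $2$. Since $C_n(z)$ decreases with $n$, the same holds for all large $n$ with a larger constant. Letting $\eps$ tend to zero completes the proof of the main theorem. \qed

\appendix

\section*{Appendix. Proofs of Lemmas~\ref{lem:finite} and~\ref{lem:capacity}}

\begin{proof}[Proof of Lemma~\ref{lem:finite}]
Suppose first that $R\leq r$. A perpendicular of length at most $r$ which ends in $\Sigma$ is radial in one of the conical balls of radius $2r$. During one passage through such a ball, $\sigma$ is perpendicular to the radial direction at most once. Between two starting points of such perpendiculars, $\sigma$ must therefore leave the ball, and so it travels a distance at least $r$. Hence there are finitely many of them.

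Now delete these starting points and move the rest of $\sigma$ sideways by the distance $r$. On each side we obtain finitely many geodesic segments of finite length, to which the first case applies. Repeating this $\lceil R/r\rceil$ times proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:capacity}]
Let $B$ be the ball of radius $2r$ about one cone point, with polar coordinates $(t,\varphi)$. Since $g=0$ for $t\leq w$, the Cauchy--Schwarz inequality gives
\[g(t,\varphi)^2\leq\log(2r/w)\int_w^{2r}|\nabla g(\tau,\varphi)|^2\,\tau\,d\tau\qquad\text{for }t\leq2r.\]
Integrating over $B$ and using $2r\leq1$, we get
\[\int_Bg^2\leq2r^2\log(1/w)\int_B|\nabla g|^2.\]
The surface $S$ is connected and bi-Lipschitz equivalent to a smooth closed surface. It therefore satisfies the Poincar\'e inequality
\[\int_Sg^2\leq C\Big(\int_Bg^2+\int_S|\nabla g|^2\Big).\]
As $(\int_Sg)^2\leq A\int_Sg^2$ and $\log(1/w)\geq\log2$, the lemma follows.
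\end{proof}

\end{document}
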